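\documentclass[11pt,twoside]{article}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}{Question}

\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\E{{\mathbb E}}
\def\Ga{\Gamma}\def\La{\Lambda}
\def\wt{\widetilde}\def\ov{\overline}
\def\Min{\operatorname{Min}}
\def\Lk{\operatorname{Lk}}
\def\Proof{\paragraph{Proof.}}
\def\Remark{\paragraph{Remark.}}
\def\done{\hfill$\square$\par\medskip}

\begin{document}

\title{\bf Aspherical manifolds with CAT(0) fundamental group\\ and no locally CAT(0) metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension $n\geq 4$ we construct a closed smooth aspherical manifold which
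has the homotopy type of a compact non-positively curved cube complex, but which carries
no locally CAT(0) metric. The obstruction survives passing to finite covers, taking
products with closed manifolds, and replacing the manifold by a homotopy equivalent one.
In dimensions five and above there are examples covered by Euclidean space.
\end{abstract}

There are two senses in which a closed aspherical manifold $M$ might be called
non-positively curved. One may ask that $M$ carry a \emph{locally CAT(0) metric}, that is,
a length metric which induces the given topology and satisfies the CAT(0) inequality in
small balls. No smooth or polyhedral structure is required of such a metric. Or one may ask
only that $\pi_1(M)$ be a \emph{CAT(0) group}, that is, that it act properly and
cocompactly by isometries on some CAT(0) space. The first condition implies the second.
In dimensions at least five, a theorem of Bartels and L\"uck \cite{BL} says that under the
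second condition the group determines $M$ up to homeomorphism. The problem treated here is
whether the group also supplies the geometry:
\begin{quote}
\emph{Does every closed aspherical manifold with CAT(0) fundamental group admit a locally
CAT(0) metric?}
\end{quote}

The answer is yes for surfaces. It is also yes in dimension three, by geometrization and
the work of Leeb \cite{Le} and Kapovich and Leeb \cite{KL}. In dimension four it is no.
Lytchak, Nagano and Stadler \cite{LNS} proved that every CAT(0) 4-manifold is homeomorphic
to $\R^4$, while Davis \cite{D1} had found closed aspherical 4-manifolds, not covered by
$\R^4$, whose groups have finite index in Coxeter groups and so are CAT(0). That obstruction
is peculiar to dimension four. It vanishes on multiplying by a circle, and CAT(0) manifolds
of higher dimension need not be Euclidean \cite{DJ}. To our knowledge the problem has
remained open in every dimension $n\geq 5$.

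We answer it in all these dimensions. For each $n\geq 4$ we describe, in
Section~\ref{Sect2}, a closed smooth aspherical $n$-manifold $M_n$, and we prove two
things about it. The first is that it has no locally CAT(0) metric, even virtually or
stably.

\begin{thmA}
Let $n\geq 4$, let $\ov M$ be a finite cover of $M_n$, and let $P$ be a closed connected
manifold, possibly a point. Then no closed topological manifold homotopy equivalent to
$\ov M\times P$ admits a locally CAT(0) metric.
\end{thmA}

The second is that its fundamental group is CAT(0), and indeed cocompactly cubulated.

\begin{thmB}
For each $n\geq 4$, the manifold $M_n$ is homotopy equivalent to a compact non-positively
curved cube complex of dimension at most $2n-2$.
\end{thmB}

Multiplying $M_4$ by tori gives examples in all dimensions $n\geq 5$ whose universal cover
is $\R^n$ (Corollary~\ref{euclid}). So, in contrast to the examples of Davis, the topology of
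the universal cover plays no part.

Several earlier constructions exclude metrics of a restricted kind. There are closed locally
CAT(0) manifolds with no Riemannian metric of non-positive curvature \cite{DJ,DJL,St}.
Lafont and Ruffoni \cite{LR}, building on \cite{DFL}, found closed aspherical manifolds with
virtually special fundamental group which cannot be triangulated, and so have no simplicial
metric. These arguments do not exclude general locally CAT(0) metrics. In another direction,
the recent preprint \cite{OA} gives a hyperbolic group, with a finite classifying space,
which is not CAT(0). There the obstruction is to actions on all CAT(0) spaces, whereas for
us the group must be CAT(0) and only the manifold may fail.

Our method comes from the paper of N.~Brady and J.~Crisp \cite{BC} on Artin groups of
geometric dimension two and CAT(0) dimension three. They observed that, in a CAT(0) space of
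the smallest conceivable dimension, the periodic flats of certain abelian subgroups are
forced to overlap, and that the resulting configuration of minsets is incompatible with the
relations of the group. In a space of larger dimension the difficulty disappears. We use the
same scheme, with Poincar\'e duality as the reason for the overlap. The manifold $M_n$
contains two tori of complementary dimension which cross once. In a CAT(0) \emph{manifold}
the corresponding minsets must then meet, and this gives an inequality
\[
\ell(ab)\;\leq\;\ell(a)+\ell(b)
\]
between translation lengths, where $a$ and $b$ are carried by the two tori. The group has
relations which make $\ell(ab)$ twice too large. In a cube complex of higher dimension the
two flats can be held apart, and the relations are satisfied.

The other ingredients also have precedents. The use of stable letters to prescribe
translation lengths goes back to Gersten \cite{Ge}, and Bridson \cite{Br} used it to bound
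CAT(0) dimension from below. Intersecting tori were used by Stadler \cite{St}, following an
exercise of Gromov, to obstruct \emph{smooth} metrics on 4-manifolds. The passage to a
closed manifold is Davis's reflection group trick \cite{D1,D2}, and finite covers are
controlled by means of a simple group of Burger and Mozes \cite{BM}.

Section~\ref{Sect1} collects what we need about minsets and intersection numbers. The
manifolds $M_n$ are built in Section~\ref{Sect2}. Theorem~A is proved in
Section~\ref{Sect3} and Theorem~B in Section~\ref{Sect4}. Some variations and open
questions are discussed in Section~\ref{Sect5}.

\section{Minsets and intersection numbers}\label{Sect1}

Our reference for CAT(0) spaces is \cite{BH}. If $Q$ is a closed manifold with a locally
CAT(0) metric then, by the Cartan--Hadamard Theorem \cite[II.4.1]{BH}, its universal cover
is a proper CAT(0) space. In particular $Q$ is aspherical.

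\begin{defn}
For an isometry $g$ of a CAT(0) space $X$ we write $\ell(g)=\inf_{x}d(x,gx)$ for the
\emph{translation length}, and $\Min(g)=\{x: d(x,gx)=\ell(g)\}$ for the \emph{minset}. For
a group $A$ of isometries we put $\Min(A)=\bigcap_{a\in A}\Min(a)$.
\end{defn}

The following statement combines II.6.2, II.6.8, II.6.10 and the Flat Torus Theorem II.7.1
of \cite{BH}.

\begin{thm}\label{minsets}
Let $\Pi$ act freely, properly and cocompactly by isometries on a proper CAT(0) space $X$.
\begin{enumerate}
\item The function $\ell$ is constant on conjugacy classes of $\Pi$. If $g\neq 1$ then
$\ell(g)>0$, and $\ell(g^k)=k\,\ell(g)$ for all $k\geq 1$.
\item If $A\leq\Pi$ is free abelian of finite rank, then $\Min(A)$ is non-empty, closed and
convex. It is a union of parallel $A$-invariant flats, and it is preserved by the centralizer
of $A$.
\end{enumerate}
\end{thm}

We also use that the nearest point projection onto a non-empty closed convex set
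$C\subset X$ is continuous, and commutes with every isometry preserving $C$
\cite[II.2.4]{BH}.

A cube complex is \emph{non-positively curved} if its vertex links are flag simplicial
complexes. By Gromov's criterion \cite[II.5.20]{BH}, a finite dimensional complex of this
kind is locally CAT(0), and so is CAT(0) if it is simply connected. A connected subcomplex
whose links are full subcomplexes of the ambient links is locally convex, and is therefore
$\pi_1$-injective \cite[II.4.14]{BH}. In a CAT(0) cube complex, a convex subcomplex has full
links, and the smallest convex subcomplex containing a given finite set of vertices is
finite.

\medskip

All homology and cohomology is taken with coefficients in $\Z/2$. Let $V$ be a connected
topological $d$-manifold without boundary, not necessarily compact, and let
$[V]\in H^{lf}_d(V)$ be its fundamental class in locally finite homology. Poincar\'e duality
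says that $u\mapsto u\cap[V]$ is an isomorphism $H^k(V)\to H^{lf}_{d-k}(V)$. The
\emph{intersection number} of $s=u\cap[V]\in H_{d-k}^{lf}(V)$ with $t\in H_k(V)$ is
\[
s\cdot t\;=\;\langle u,t\rangle\;\in\;\Z/2\,.
\]
We need three standard properties.

\begin{description}
\item[(I1)] If $f:V\to V'$ is a proper homotopy equivalence between $d$-manifolds, then
$f_*s\cdot f_*t=s\cdot t$. This holds because $f_*[V]=[V']$ and the cap product is natural.

\item[(I2)] If $s$ is carried by a closed set $F$, and $t$ by a compact set disjoint from
$F$, then $s\cdot t=0$. This holds because duality commutes with restriction to the open set
$V\setminus F$, on which $s$ vanishes.

\item[(I3)] Let $t$ be the class of a compact locally flat $k$-dimensional submanifold $T$,
and let $s$ be represented by a proper map to $V$ from a $(d-k)$-manifold. Suppose that just
one point maps into $T$, and that near this point the map is an embedding transverse to $T$.
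Then $s\cdot t=1$.
\end{description}

Here \emph{transverse} means that in some chart the two submanifolds are complementary
coordinate subspaces.

\section{The manifolds $M_n$}\label{Sect2}

Fix $n\geq 4$. We first build a non-positively curved cube complex $K$, in which two tori are
kept apart. We then thicken $K$ to an $n$-manifold with boundary in which the tori cross, and
finally remove the boundary by reflecting.

\subsection{A cube complex}

Call a non-trivial closed edge path in a cube complex \emph{straight} if, each time it passes
a vertex, its incoming and outgoing edges give distinct non-adjacent vertices of the link.

Burger and Mozes \cite{BM} constructed an infinite simple group $\La$ which acts freely and
cocompactly on a product of two locally finite regular trees, preserving the factors. The
quotient is a compact non-positively curved square complex $Y$, whose edges are divided into
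horizontal and vertical ones. The horizontal edges form a finite graph in which every vertex
has valence at least two. So there is a horizontal closed edge path $\gamma$ without
backtracking. No corner of a square has two horizontal sides, so $\gamma$ is straight. Let $m$
be its length.

Let $T_1=\R^2/m\Z^2$ and $T_2=\R^{n-2}/m\Z^{n-2}$, each tiled by unit cubes. Form $K_0$ by
joining the origin of $T_1$ to the origin of $T_2$ with a new path $e$ of $m$ edges. Let
$\alpha\subset T_1$ and $\beta\subset T_2$ be the first coordinate circles through the
origins, and put
\[
\delta\;=\;\alpha\, e\,\beta\, e^{-1}.
\]
The paths $\alpha$, $\beta$ and $\delta$ have lengths $m$, $m$ and $4m$. All three are
straight, because opposite directions in a torus are not adjacent in the link and $e$ lies in
no square.

Define $K$ by attaching three cylinders to $K_0\sqcup Y$, each consisting of a single ring of
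squares. They join
\[
\alpha \text{ to }\gamma,\qquad \beta\text{ to }\gamma,\qquad \delta\text{ to }\gamma^4.
\]
Put $\Ga=\pi_1(K)$, based at the origin of $T_1$. Using $e$ to connect the base points, write
$A=\pi_1(T_1)$, $B=\pi_1(T_2)$, $a=[\alpha]\in A$ and $b=[\beta]\in B$. Identify $\La$ with
$\pi_1(Y)$ and let $c=[\gamma]\in\La$.

\begin{lemma}\label{complexK}
The complex $K$ is compact, non-positively curved and of dimension $n-2$. The groups $A*B$ and
$\La$ embed in $\Ga$, so that in particular $A\cap B=1$. In $\Ga$, the elements $a$ and $b$
are conjugate to $c$, and $ab$ is conjugate to $c^4$.
\end{lemma}

\Proof
The links of $K_0\sqcup Y$ are flag. Each passage of an attaching path through a vertex adds
one new vertex to the link there, together with two edges joining it to old vertices. As the
path is straight, these two old vertices are distinct and non-adjacent. Hence the link remains
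simplicial, no new triangle appears in its 1-skeleton, and the old link is full in the new one.
So $K$ is non-positively curved, and $K_0$ and $Y$ are $\pi_1$-injective. We have
$\pi_1(K_0)=A*B$ and $[\delta]=ab$, and the three cylinders provide the conjugacies.
\done

\subsection{A thickening in which the tori cross}

\begin{lemma}\label{thicken}
There are a compact smooth $n$-manifold $N$ with non-empty boundary, embeddings of $T_1$ and
$T_2$ in the interior of $N$, and a homotopy equivalence $N\simeq K$, with the following
properties.
\begin{enumerate}
\item The two tori meet in a single point $x_0$, and are transverse there.
\item The induced isomorphism $\pi_1(N,x_0)\cong\Ga$ takes the fundamental groups of the
embedded tori to $A$ and $B$.
\end{enumerate}
\end{lemma}

\Proof
Choose small discs $D^2\subset T_1$ and $D^{n-2}\subset T_2$ about the origins. Let $N_0$ be
the plumbing obtained by gluing $T_1\times D^{n-2}$ to $D^2\times T_2$ along their common
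subset $D^2\times D^{n-2}$ and smoothing the corners. The cores $T_1\times 0$ and $0\times T_2$
cross transversely in one point $x_0$, and $N_0$ deformation retracts to their union
$T_1\vee T_2$. The manifold $N_0$ is orientable. Handle decompositions of the two tori give
one of $N_0$, with $0$-handle $D^2\times D^{n-2}$, in which all indices are at most
$\max\{2,n-2\}=n-2$.

Every cell of $K$ outside the two tori has dimension at most two. Collapse $e$, and then a
forest joining the remaining vertices outside the tori to the tori. This shows that $K$ is
homotopy equivalent to a complex obtained from $T_1\vee T_2$ by attaching finitely many
1-cells and 2-cells, by an equivalence which is the identity on each torus.

For each 1-cell attach a 1-handle to $N_0$, keeping the manifold orientable, and call the
result $N_1$. Its handles still have index at most $n-2$. Turning the decomposition upside
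down, we see that $N_1$ is built from $\partial N_1$ with handles of index at least two.
Therefore $\partial N_1$ is connected and $\pi_1(\partial N_1)\to\pi_1(N_1)$ is onto. So the
attaching maps of the 2-cells are homotopic to loops in $\partial N_1$. Since $\partial N_1$ is
orientable and of dimension at least three, these loops may be taken to be disjoint embedded
circles, and they have trivial normal bundles. Attaching 2-handles along them gives $N$.
\done

\subsection{Reflecting in the boundary}\label{reflect}

We recall the reflection group trick in the form given in \cite[Section 11.1]{D2}. Let $N$ be
any compact smooth aspherical $n$-manifold with non-empty boundary, and let $\Ga=\pi_1(N)$. Let
$L$ be a flag triangulation of $\partial N$, for instance the barycentric subdivision of a
smooth triangulation. Its preimage $\wt L$ in the universal cover $\wt N$ is again a flag
complex. Let $\mathcal V$ be the vertex set of $\wt L$, on which $\Ga$ acts freely with
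finitely many orbits. Define the right-angled Coxeter group
\[
W\;=\;\langle\, v\in\mathcal V \;\mid\; v^2=1,\ \ vw=wv \text{ if $v,w$ span an edge of }\wt L\,\rangle .
\]
The group $\Ga$ permutes the generators of $W$, so we may form $W\rtimes\Ga$. Let $G$ be the
kernel of the homomorphism
\[
W\rtimes\Ga\;\longrightarrow\;(\Z/2)^{\mathcal V/\Ga}
\]
which kills $\Ga$ and sends $v$ to the basis element indexed by its orbit. Thus $G$ has finite
index and contains $\Ga$.

For $v\in\mathcal V$, the \emph{mirror} of $v$ is its closed star in the barycentric
subdivision of $\wt L$. Let $\wt M$ be obtained from $W\times\wt N$ by identifying $(w,x)$ with
$(wv,x)$ whenever $x$ lies in the mirror of $v$.

\begin{thm}[Davis \cite{D1}, {\cite[Chapters 10 and 11]{D2}}]\label{davis}
The space $\wt M$ is a contractible $n$-manifold, on which $W\rtimes\Ga$ acts properly and
cocompactly. The subgroup $G$ is torsion free, and $M=\wt M/G$ is a closed aspherical manifold
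which admits a smooth structure. The subspace $\{1\}\times\wt N$ projects to an embedded copy
of $N$ in $M$, and the inclusion $N\subset M$ induces the inclusion $\Ga\leq G$.
\end{thm}

\begin{defn}
We define $M_n$ to be the manifold $M$ obtained in this way from the manifold $N$ of
Lemma~\ref{thicken}. (This $N$ is aspherical, since it is homotopy equivalent to $K$.)
\end{defn}

Choose a lift $\wt x_0\in\wt M_n$ of $x_0$, in the chamber $\{1\}\times\wt N$. Let $\wt T_i$
be the component of the preimage of $T_i$ which contains $\wt x_0$. The groups $A$ and $B$ act
cocompactly on $\wt T_1$ and $\wt T_2$ respectively. A common point of $\wt T_1$ and $\wt T_2$
lies over $x_0$, and so belongs to $A\wt x_0\cap B\wt x_0$. Since $A\cap B=1$, we get
\begin{equation}\label{onepoint}
\wt T_1\cap\wt T_2\;=\;\{\wt x_0\},
\end{equation}
and the intersection is transverse.

\section{An obstruction to locally CAT(0) metrics}\label{Sect3}

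In this section we prove Theorem~A. The first step is to show that, in a CAT(0) manifold, a
topological crossing forces invariant convex sets to meet.

\begin{prop}\label{meet}
Let $R$ be a closed aspherical manifold with fundamental group $\Pi$ and universal cover $E$.
For $i=1,2$, let $S_i\subset E$ be a properly embedded locally flat submanifold without
boundary, and let $H_i\leq\Pi$ preserve $S_i$ and act cocompactly on it. Suppose that
\begin{enumerate}
\item $H_1\cap H_2=1$, and
\item $S_1$ and $S_2$ have complementary dimensions and meet in a single point, at which they
are transverse.
\end{enumerate}
Let $Q$ be a closed manifold with a locally CAT(0) metric, and use a homotopy equivalence
$R\to Q$ to let $\Pi$ act on the universal cover $X$ of $Q$. If $C_i\subset X$ is non-empty,
closed, convex and $H_i$-invariant for $i=1,2$, then $C_1\cap C_2\neq\emptyset$.
\end{prop}

\Proof
The manifolds $R$ and $Q$ have the same dimension. The homotopy equivalence lifts to a
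$\Pi$-equivariant map $f:E\to X$. Since $R$ and $Q$ are compact, the induced map of covers
\[
\ov f:E/H_2\longrightarrow X/H_2
\]
is a proper homotopy equivalence. We shall compute an intersection number in these covers.

We begin with a remark on properness. Let $D$ be $E$ or $X$, and let $F:S_1\times[0,1]\to D$
be continuous and $H_1$-equivariant. We claim that the composite map to $D/H_2$ is proper.
Choose a compact set $J\subset S_1$ with $H_1J=S_1$. Any compact subset of $D/H_2$ lies in the
image of a compact set $J'\subset D$. If $h\in H_1$ and the composite sends a point of
$hJ\times[0,1]$ into that image, then
\[
kh\,F(J\times[0,1])\cap J'\neq\emptyset\qquad\text{for some }k\in H_2 .
\]
Since $\Pi$ acts properly, $kh$ lies in a fixed finite set. By (1), distinct elements of $H_1$
lie in distinct cosets $H_2h$. So only finitely many $h$ occur, which proves the claim.

In particular $S_1\to E/H_2$ is proper, and defines a locally finite class $s$. Let $t$ be the
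class of the compact submanifold $S_2/H_2$ of $E/H_2$. The preimage of this submanifold in $E$
is $S_2$. By (2), exactly one point of $S_1$ maps into it, and does so transversely. Properties
(I3) and (I1) now give
\begin{equation}\label{one}
\ov f_*s\cdot\ov f_*t\;=\;s\cdot t\;=\;1 .
\end{equation}

Let $f_i:S_i\to C_i$ be the restriction of $f$ followed by nearest point projection onto
$C_i$. This map is $H_i$-equivariant. Moving along geodesics gives an $H_i$-equivariant
homotopy from $f|_{S_i}$ to $f_i$. For $i=2$ the homotopy descends to the compact manifold
$S_2/H_2$, so $\ov f_*t$ is carried by the compact image of $f_2(S_2)$ in $X/H_2$. For $i=1$
the homotopy is proper as a map to $X/H_2$, by the claim. So $\ov f_*s$ is carried by the image
of $f_1(S_1)$, and that image is closed.

By (\ref{one}) and (I2), the two images meet. That is, $f_1(x_1)=kf_2(x_2)$ for some
$x_i\in S_i$ and some $k\in H_2$. The left side lies in $C_1$, and the right side lies in
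$kC_2=C_2$.
\done

\begin{thm}\label{main}
Let $\ov M$ be a finite cover of $M_n$, and let $P$ be a closed connected manifold. A closed
manifold $Q$ which is homotopy equivalent to $\ov M\times P$ has no locally CAT(0) metric.
\end{thm}

\Proof
Suppose that $Q$ has such a metric, and let $X$ be its universal cover. Then $Q$, and hence
$\ov M\times P$, is aspherical. The metric and the homotopy equivalence both lift to finite
covers, so we may assume that $G_1=\pi_1(\ov M)$ is normal in $G=\pi_1(M_n)$. The group
$\Pi=G_1\times\pi_1(P)$ acts freely, properly and cocompactly on $X$. We write $\ell$ for
translation length in $X$, and $g\mapsto{}^{u}g=ugu^{-1}$ for conjugation by $u\in G$.

The group $\La$ is infinite and simple, so it maps trivially to the finite group $G/G_1$. Thus
$c$ lies in $G_1$, as do all of its conjugates in $G$. By Lemma~\ref{complexK}, these include
the conjugates of $a$ and of $b$. The number $\ell({}^{u}c)$ depends only on the coset $G_1u$,
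so we may define
\[
\mu\;=\;\max_{u\in G}\ \ell({}^{u}c).
\]
Since $c\neq 1$, we have $\mu>0$ by Theorem~\ref{minsets}(1).

Fix $u\in G$, and put
\[
A_u={}^{u}A\cap G_1,\qquad B_u={}^{u}B\cap G_1 .
\]
These are free abelian groups, of finite index in ${}^{u}A$ and ${}^{u}B$, and they contain
${}^{u}a$ and ${}^{u}b$ respectively. We apply Proposition~\ref{meet} to $R=\ov M\times P$,
whose universal cover is $E=\wt M_n\times\wt P$. Choose $y\in\wt P$ and set
\[
\begin{aligned}
S_1&=u\wt T_1\times\wt P, &\qquad H_1&=A_u\times\pi_1(P), &\qquad C_1&=\Min(A_u),\\
S_2&=u\wt T_2\times\{y\}, &\qquad H_2&=B_u, &\qquad C_2&=\Min(B_u).
\end{aligned}
\]
Each $H_i$ acts cocompactly on $S_i$. Hypothesis (1) of the proposition holds because
$A\cap B=1$, and hypothesis (2) holds by (\ref{onepoint}). The group $H_1$ centralizes $A_u$,
and $H_2$ centralizes $B_u$. So, by Theorem~\ref{minsets}(2), each $C_i$ is non-empty, closed,
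convex and $H_i$-invariant.

We conclude that there is a point $x\in\Min(A_u)\cap\Min(B_u)$. Both ${}^{u}a$ and ${}^{u}b$
realize their translation lengths at $x$. Hence
\begin{equation}\label{ineq}
\ell\big({}^{u}(ab)\big)\;\leq\;d\big(x,{}^{u}a\,{}^{u}b\,x\big)
\;\leq\;d(x,{}^{u}a\,x)+d(x,{}^{u}b\,x)
\;=\;\ell({}^{u}a)+\ell({}^{u}b)\;\leq\;2\mu .
\end{equation}

This holds for every $u\in G$. But $ab$ is conjugate in $G$ to $c^4$. So we may choose $u$ in
such a way that ${}^{u}(ab)$ is the fourth power of a conjugate of $c$ with translation length
$\mu$. Then (\ref{ineq}) reads $4\mu\leq 2\mu$, contradicting $\mu>0$.
\done

\section{Cubulating the fundamental group}\label{Sect4}

It remains to show that $G$ is a CAT(0) group. We prove the general fact that the reflection
group trick preserves cocompact cubulation. Constructions of the same kind are used for wreath
products of groups acting on cube complexes (see for instance \cite{Gen}), and the statement
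may be known to experts. We give a direct proof.

\begin{thm}\label{cubulate}
Let $N$ be a compact smooth $n$-manifold with non-empty boundary which is homotopy equivalent to
a compact non-positively curved cube complex $K$. Then the closed manifold $M$ of
Theorem~\ref{davis} is homotopy equivalent to a compact non-positively curved cube complex of
dimension at most $n+\dim K$.
\end{thm}

We keep the notation of Subsection~\ref{reflect}. By a \emph{clique} we mean the vertex set of
a simplex of $\wt L$, or the empty set. A clique has at most $n$ elements. Since $\wt L$ is
flag, any set of pairwise adjacent vertices is a clique.

\subsection{The two factors}

The complex we want will be a subcomplex of a product. The first factor is the Davis complex
$\Sigma$ of $W$ (see \cite{D2}). Its vertex set is $W$. For each clique $\sigma$, each coset of
the subgroup $\langle\sigma\rangle\cong(\Z/2)^{\sigma}$ is the vertex set of a cube, which we
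say has \emph{type} $\sigma$. The complex $\Sigma$ is contractible, its vertex links are copies
of $\wt L$, and two cubes which meet do so in a common face. It is not locally finite if $\Ga$
is infinite. The group $W\rtimes\Ga$ acts on $\Sigma$, with $W$ acting by left multiplication
and $\Ga$ by automorphisms of $W$. An element $g\in\Ga$ takes cubes of type $\sigma$ to cubes
of type $g\sigma$.

The second factor is the CAT(0) cube complex $Z=\wt K$, on which $W\rtimes\Ga$ acts through its
quotient $\Ga$. Since $\Ga$ acts freely on $\mathcal V$, there is an equivariant map $\phi$
from $\mathcal V$ to the vertex set of $Z$. For $v\in\mathcal V$, let $Z_v$ be the smallest
convex subcomplex of $Z$ which contains $\phi(v)$ and contains $\phi(w)$ for every neighbour
$w$ of $v$. For a clique $\sigma$, put
\[
Z_\sigma=\bigcap_{v\in\sigma}Z_v\,,\qquad\text{with }Z_\emptyset=Z .
\]

\begin{lemma}\label{hulls}
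Each $Z_\sigma$ is a non-empty convex subcomplex of $Z$, and $gZ_\sigma=Z_{g\sigma}$ for
$g\in\Ga$. Each vertex of $Z$ lies in $Z_v$ for only finitely many $v$.
\end{lemma}

\Proof
If $v\in\sigma$ then $\phi(v)\in Z_w$ for every $w\in\sigma$, so $Z_\sigma$ is non-empty.
Convexity and equivariance are immediate. Since $\wt L$ is locally finite, each $Z_v$ is a
finite complex. The last assertion follows, because $\mathcal V/\Ga$ is finite and $\Ga$ acts
properly on $Z$.
\done

\subsection{Assembling the complex}

Writing $\sigma(q)$ for the type of a cube $q$ of $\Sigma$, define
\[
U\;=\;\bigcup_{q}\ q\times Z_{\sigma(q)}\ \subset\ \Sigma\times Z .
\]
This is a subcomplex of dimension at most $n+\dim K$. If $q'$ is a face of $q$, then
$\sigma(q')\subset\sigma(q)$ and so $Z_{\sigma(q')}\supset Z_{\sigma(q)}$. Hence a product
$q\times r$ of two cubes lies in $U$ if and only if $r\subset Z_{\sigma(q)}$.

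\begin{lemma}\label{UCAT0}
The cube complex $U$ is CAT(0).
\end{lemma}

\Proof
We first show that $U$ is contractible. Let $\rho:U\to\Sigma$ be the projection, and let $q$ be
a cube of $\Sigma$. Then $\rho^{-1}(q)$ is the union of the sets $q'\times Z_{\sigma(q')}$ over
the faces $q'$ of $q$. Choose a point $z_0\in Z_{\sigma(q)}$. Each of the convex sets
$Z_{\sigma(q')}$ contains $z_0$. So moving the second coordinate along geodesics to $z_0$
deformation retracts $\rho^{-1}(q)$ onto $q\times\{z_0\}$, and $\rho^{-1}(q)$ is contractible.
The cover of $\Sigma$ by its cubes, and the cover of $U$ by their preimages, therefore have the
same nerve, and in both covers all non-empty intersections are contractible. By the nerve
theorem $U$ is homotopy equivalent to $\Sigma$.

Now let $(w,z)$ be a vertex of $U$. Its link is a subcomplex of the join $\wt L*\Lk(z,Z)$, and
so is simplicial. Take a set of pairwise adjacent vertices of this link. It consists of a set
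$\sigma\subset\mathcal V$ and a set $\tau$ of edges of $Z$ at $z$. The elements of $\sigma$ are
pairwise adjacent in $\wt L$, so $\sigma$ is a clique. The edges in $\tau$ are pairwise adjacent
in the flag complex $\Lk(z,Z)$, so they span a cube $r$ at $z$. (If $\tau$ is empty then
$r=\{z\}$.) Let $v\in\sigma$. Since $v$ is a vertex of the link, we have $z\in Z_v$. Since $v$
is adjacent in the link to each member of $\tau$, every edge in $\tau$ lies in $Z_v$. The links
of the convex subcomplex $Z_v$ are full, so $r\subset Z_v$. Thus $r\subset Z_\sigma$, and
$\sigma\cup\tau$ spans a simplex of the link. All links of $U$ are therefore flag, and Gromov's
criterion applies.
\done

\paragraph{Proof of Theorem~\ref{cubulate}.}
By Lemma~\ref{hulls}, the complex $U$ is locally finite, and it is invariant under the diagonal
action of $W\rtimes\Ga$ on $\Sigma\times Z$. Its vertex set is $W\times Z^{(0)}$. The group $W$
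acts simply transitively on the first factor, and $\Ga$ acts freely with finitely many orbits on
the second. So $W\rtimes\Ga$ acts freely on the vertices of $U$, with finitely many orbits. It
follows that the action on $U$ is proper and cocompact.

The subgroup $G$ is torsion free and of finite index, so it acts freely and cocompactly. By
Lemma~\ref{UCAT0}, the quotient $U/G$ is a compact non-positively curved cube complex with
fundamental group $G$. Both $U/G$ and $M$ are aspherical, so they are homotopy equivalent.
\done

Theorem~B follows on applying Theorem~\ref{cubulate} to the manifold $N$ of
Lemma~\ref{thicken}, for which $\dim K=n-2$. Together, our two theorems also give examples
with the simplest possible universal cover.

\begin{corollary}\label{euclid}
For each $n\geq 5$ there is a closed smooth $n$-manifold, covered by $\R^n$, which is homotopy
equivalent to a compact non-positively curved cube complex of dimension at most $n+2$, and none
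of whose finite covers admits a locally CAT(0) metric.
\end{corollary}

\Proof
Take the product of $M_4$ with the torus $T^{n-4}$. Its universal cover
$\wt M_4\times\R^{n-4}$ is a contractible smooth manifold of dimension at least five which is
simply connected at infinity. So it is $\R^n$, by the theorem of Stallings \cite{Sta}. The cube
complex is the product of $T^{n-4}$ with the one given by Theorem~B. Any finite cover is itself
finitely covered by the product of a finite cover of $M_4$ with a torus. Locally CAT(0) metrics
lift to covers, so Theorem~A applies.
\done

\section{Variations and open questions}\label{Sect5}

The proof of Proposition~\ref{meet} uses nothing about the local topology of $Q$ beyond
Poincar\'e duality, with $\Z/2$ coefficients, in its covers. Theorem~A therefore holds equally
when $Q$ is a closed ANR homology manifold. This does not decide the CAT(0) dimension of
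$\pi_1(M_n)$ in the sense of \cite{BC}, since an $n$-dimensional space on which the group acts
need not be a homology manifold. Theorem~B places that dimension between $n$ and $2n-2$.

\begin{question}
Does $\pi_1(M_n)$ act properly and cocompactly on a CAT(0) space of dimension $n$?
\end{question}

The simple group $\La$ was needed only to handle finite covers. If $Y$ is replaced by a circle
of length one, then $\Ga$ becomes
\[
\langle\, A*B,\ s,\ t\;\mid\; sas^{-1}=b,\ \ ta^4t^{-1}=ab\,\rangle .
\]
Theorem~B holds for the resulting manifold $M$ without change, and the proof of
Theorem~\ref{main} applies to $M\times P$ on taking $G_1=G$. We do not know what happens in the
finite covers of this simpler example. The groups $\pi_1(M_n)$ contain $\La$, and so are not
residually finite.

\begin{question}
Is there a closed aspherical manifold of dimension at least five, with residually finite CAT(0)
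fundamental group, which has no finite cover with a locally CAT(0) metric?
\end{question}

For $n\geq 5$ our examples can be covered by Euclidean space. We make no such claim for $M_4$.

\begin{question}
Is there a closed 4-manifold, covered by $\R^4$, which has CAT(0) fundamental group but no
locally CAT(0) metric?
\end{question}

Finally, it is essential to our argument that the crossing submanifolds have abelian groups.
Proposition~\ref{meet} gives no information about where the two convex sets meet. For minsets
this does not matter, because the displacement of each element is constant on its minset. For
the convex hulls of quasiconvex subgroups of a hyperbolic group it matters a great deal, and we
see no analogue of (\ref{ineq}).

\begin{question}
Let $M$ be a closed aspherical manifold of dimension at least five whose fundamental group is
both word-hyperbolic and CAT(0). Must $M$ admit a locally CAT(0) metric?
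\end{question}

\begin{thebibliography}{99}

\bibitem{BL} A.~Bartels and W.~L\"uck, \emph{The Borel Conjecture for hyperbolic and
CAT(0)-groups}, Ann.\ of Math.\ 175 (2012).

\bibitem{BC} N.~Brady and J.~Crisp, \emph{Two-dimensional Artin groups with CAT(0) dimension
three}, Geom.\ Dedicata 94 (2002); arXiv:math/0012102.

\bibitem{Br} M.~R.~Bridson, \emph{Length functions, curvature and the dimension of discrete
groups}, Math.\ Res.\ Lett.\ 8 (2001).

\bibitem{BH} M.~R.~Bridson and A.~Haefliger, \emph{Metric Spaces of Non-Positive Curvature},
Grundlehren der mathematischen Wissenschaften 319, Springer, 1999.

\bibitem{BM} M.~Burger and S.~Mozes, \emph{Lattices in product of trees}, Publ.\ Math.\
IH\'ES 92 (2000).

\bibitem{D1} M.~W.~Davis, \emph{Groups generated by reflections and aspherical manifolds not
covered by Euclidean space}, Ann.\ of Math.\ 117 (1983).

\bibitem{D2} M.~W.~Davis, \emph{The Geometry and Topology of Coxeter Groups}, Princeton
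University Press, 2008.

\bibitem{DFL} M.~W.~Davis, J.~Fowler and J.-F.~Lafont, \emph{Aspherical manifolds that cannot
be triangulated}, Algebr.\ Geom.\ Topol.\ 14 (2014).

\bibitem{DJ} M.~W.~Davis and T.~Januszkiewicz, \emph{Hyperbolization of polyhedra},
J.~Differential Geom.\ 34 (1991).

\bibitem{DJL} M.~W.~Davis, T.~Januszkiewicz and J.-F.~Lafont, \emph{4-dimensional locally
CAT(0)-manifolds with no Riemannian smoothings}, Duke Math.\ J.\ 161 (2012).

\bibitem{Gen} A.~Genevois, \emph{Cubical-like geometry of quasi-median graphs and applications
to geometric group theory}, thesis, Aix-Marseille Universit\'e, 2017.

\bibitem{Ge} S.~M.~Gersten, \emph{The automorphism group of a free group is not a CAT(0)
group}, Proc.\ Amer.\ Math.\ Soc.\ 121 (1994).

\bibitem{KL} M.~Kapovich and B.~Leeb, \emph{Actions of discrete groups on nonpositively curved
spaces}, Math.\ Ann.\ 306 (1996).

\bibitem{LR} J.-F.~Lafont and L.~Ruffoni, \emph{Relative cubulation of relative strict
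hyperbolization}, with an appendix by D.~Groves and J.~Manning, J.~London Math.\ Soc.\ (2025).

\bibitem{Le} B.~Leeb, \emph{3-manifolds with(out) metrics of nonpositive curvature}, Invent.\
Math.\ 122 (1995).

\bibitem{LNS} A.~Lytchak, K.~Nagano and S.~Stadler, \emph{CAT(0) 4-manifolds are Euclidean},
Geom.\ Topol.\ 28 (2024).

\bibitem{OA} OpenAI, \emph{A hyperbolic group with no geometric CAT(0) action}, preprint,
September 2026, \texttt{github.com/openai/math}.

\bibitem{St} S.~Stadler, \emph{An obstruction to the smoothability of singular nonpositively
curved metrics on 4-manifolds by patterns of incompressible tori}, Geom.\ Funct.\ Anal.\ 25
(2015).

\bibitem{Sta} J.~Stallings, \emph{The piecewise-linear structure of Euclidean space}, Proc.\
Cambridge Philos.\ Soc.\ 58 (1962).

\end{thebibliography}

\end{document}
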